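\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\Sph}{{\mathbf S}}
\newcommand{\KO}{{\mathbf{KO}}}
\newcommand{\KGL}{{\mathbf{KGL}}}
\newcommand{\HZ}{{\mathbf H}\Z}
\newcommand{\tHZ}{\widetilde{\mathbf H}\Z}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
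\theoremstyle{remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title{{\bf The $\mathbf{KO}$-degree map in all degrees and applications}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the natural homomorphism $K^{MW}_n(F)\to GW^n_n(F)$ is injective for every field $F$ and every integer $n$, and in characteristic unequal to $2$ we compute its cokernel up to extensions. This map had been determined for $n\leq 3$ by Asok and Fasel, and for $n\leq 5$ by Kolderup, R\"ondigs and {\O}stv{\ae}r. As applications of the method, we show that the kernel of the map from Milnor to Quillen K-theory of a field is killed by $2$, and we prove Suslin's conjecture on the image of the Suslin--Hurewicz map in all degrees.
\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
\tableofcontents
\end{footnotesize}

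\section{Introduction}
This paper concerns the degree map in Hermitian K-theory studied by Asok and Fasel in \cite{AF}. Over a field of characteristic unequal to $2$, they used Suslin matrices to construct maps $\Psi_n:\A^n\setminus 0\to\Omega^{-n}_{\pone}O$ that are unstable forms of the unit map $\Sph\to\KO$. On the first non-vanishing $\A^1$-homotopy sheaf of its source, $\Psi_n$ induces, up to a unit, the natural homomorphism
\[
\mu_n:K^{MW}_n(F)\longrightarrow GW^n_n(F)
\]
from Milnor--Witt K-theory to Grothendieck--Witt groups \cite[Theorem 4.2.2]{AF}.

Asok and Fasel extended Matsumoto's theorem by proving that $\mu_n$ is bijective for $n\leq 3$, and they left open whether $\mu_4$ is injective. Kolderup, R\"ondigs and {\O}stv{\ae}r have since determined $\mu_n$ for $n\leq 5$ and all fields, by analyzing the first differentials in the very effective slice spectral sequence \cite[\S 9]{KRO}. The number of differentials that could hit $K^{MW}_n(F)$ grows with $n$. In Quillen K-theory such differentials do occur, since $\{-1,-1,-1,-1\}$ vanishes in $K_4(\Q)$. Our main result says that in Hermitian K-theory they never do.

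\begin{thmintro}[See Theorem \ref{thm:main} and Corollary \ref{cor:char2}]\label{thmintro:main}
Let $F$ be a field and $n$ an integer.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The homomorphism $\mu_n:K^{MW}_n(F)\to GW^n_n(F)$ is injective.
\item If $F$ has characteristic unequal to $2$, the cokernel of $\mu_n$ has a natural finite filtration whose graded pieces are
\[
H^{n-4j}(F,\Z(n-2j)),\qquad K^M_{n+2-8j}(F)/2,\qquad K^M_{n+1-8j}(F)/2\qquad (j\geq 1).
\]
\end{enumerate}
\end{thmintro}

In particular, $\Psi_n$ induces a monomorphism $\boldsymbol\pi^{\A^1}_{n-1}(\A^n\setminus 0)\to\mathbf{GW}^n_n$ for every $n\geq 2$.

\begin{remintro}
For $n\leq 3$ all the groups in (2) vanish. For $n=4$ and $5$ only $H^0(F,\Z(2))$ and $H^1(F,\Z(3))$ remain, so surjectivity of $\mu_4$ is an instance of the Beilinson--Soul\'e vanishing conjecture. We do not address that conjecture, nor the extension problems in (2). The group $H^1(F,\Z(3))$ contains an element of order $2$, so for $n\geq5$ the map $\mu_n$ is never surjective for $F(t_1,\dots,t_{n-5})$. The first new case is $GW^6_6(F)=KSp_6(F)$, with graded pieces $K^{MW}_6(F)$, $H^2(F,\Z(4))$, $\Z/2$ and $H^{-2}(F,\Z(2))$.
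\end{remintro}

The method also applies to Quillen K-theory. Call $F$ \emph{non-exceptional} if it has positive characteristic or contains a number field $k$ such that $\mathrm{Gal}(k(\mu_{2^\infty})/k)$ is procyclic. Any field containing $\sqrt{-1}$ or $\sqrt{-2}$ is non-exceptional.

\begin{thmintro}[See Theorem \ref{thm:milnor}]
For every field $F$ and every $n$, the kernel of $K^M_n(F)\to K_n(F)$ is killed by $2$. It is zero if $F$ is non-exceptional.
\end{thmintro}

Kahn proved injectivity for fields containing a separably closed subfield \cite[Theorem A.4.1]{KahnApp}. In the opposite direction, Suslin \cite{Suslin} defined a homomorphism $K_n(F)\to K^M_n(F)$ for infinite $F$, showed that it is $\pm(n-1)!$ on symbols, and conjectured that symbols account for its whole image. This was proved for $n=3$ by Merkurjev--Suslin and Rost (see \cite[\S 1]{AFW}). In characteristic unequal to $2$ and $3$, it was proved for $n=5$ by Asok, Fasel and Williams \cite{AFW} and for $n=4$ by R\"ondigs \cite{Roendigs}.

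\begin{thmintro}[See Theorem \ref{thm:suslin}]
For every infinite field $F$ and every $n\geq 1$, the image of the Suslin--Hurewicz map $K_n(F)\to K^M_n(F)$ is $(n-1)!\,K^M_n(F)$.
\end{thmintro}

We close with a description of the proof of Theorem \ref{thmintro:main}. A familiar argument with Adams operations shows that the differentials have finite order, so they factor through homotopy with finite coefficients. We generate these homotopy groups by maps defined over the prime field, where the differentials can be computed. For K-theory of non-exceptional fields the generators are transfers of products of symbols and Bott elements; this idea, and in essence Proposition \ref{prop:generation}(1), are due to Kahn \cite{KahnLQ,KahnSemi}. Such transfers do not suffice at the prime $2$ in general. The new ingredients are Proposition \ref{prop:generation}(2), which finds the missing classes in the first homotopy sheaf of a twisted Moore spectrum, and Proposition \ref{prop:lift}, which maps these spectra into the slice tower of $\KO$.

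\subsubsection*{Notation/Conventions}
The base field $k$ is finite or a number field, and $F$ is an arbitrary extension of $k$. We work in the stable motivic homotopy category over $k$. We write $[-,-]$ for its morphisms, $[-,-]_F$ for morphisms after base change, and
\[
\pi_i(E)_n(F):=[S^{i-n,-n},E]_F .
\]
Thus $\pi_i(\KO)_n=GW^n_{n+i}$, $\pi_i(\KGL)_n=K_{n+i}$ and $\pi_i(\Sigma^{a,b}\HZ)_n=H^{n+a-i}(-,\Z(n+b))$. Connectivity refers to the homotopy $t$-structure. By Morel's theorem $\pi_0(\Sph)_n=K^{MW}_n$ \cite{Morel}, and as in \cite[\S 4]{AF} we regard $\mu_n$ as induced by the unit map. In characteristic $2$ this is the definition of $\mu_n$, with $\KO$ the spectrum of \cite{CHN}.

Whenever a prime $\ell$ is fixed, all spectra and groups are localized at $\ell$, and $M,N$ denote powers of $\ell$. We write $E/N$ for the smash product of $E$ with the Moore spectrum. For $N\mid M$, \emph{reduction} is the map $E/M\to E/N$ of degree $1$ on the bottom cell and $M/N$ on the top cell.

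\section{Grothendieck--Witt groups and motivic cohomology}
In this section we recall the towers relating $\KO$ and $\KGL$ to motivic cohomology, and we give a criterion for their differentials to vanish on fields.

\subsection{Recollections}
We will use the following facts. Recall also that $H^a(F,\Z(b))=0$ for $a>b$.
\begin{enumerate}[label=(R\arabic*),noitemsep,topsep=1pt]
\item If $\ell$ is invertible in $F$, then $H^a(F,\Z_{(\ell)}(b))$ agrees with its \'etale version for $a\leq b+1$, and $H^a(F,\Z/N(b))=H^a(F,\mu_N^{\otimes b})$ for $a\leq b$ \cite{Voevodsky}. In particular $H^a(F,\Z/2(b))=\tau^{b-a}K^M_a(F)/2$ in this range.
\item If $\ell=\operatorname{char}F$, then $H^a(F,\Z/N(b))=0$ for $a\neq b$ \cite{GL}.
\item The group $K^{MW}_n(F)$ is the fiber product of $K^M_n(F)$ and $I^n(F)\subset W(F)$ over $K^M_n(F)/2$ (\cite{MorelI}; see \cite[\S 2]{Deglise} for all characteristics).
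\item For a finite Galois module $V$, the map $H^a(\Q,V)\to H^a(\R,V)$ is bijective for $a\geq3$ and surjective for $a=2$ \cite[I.4.10, I.4.16]{Milne}. It is also surjective for $a=1$ and $V=\Z/2$.
\item For $a\geq 3$ the group $H^a(k,\Z(b))$ is killed by $2$, and it is zero if $k$ has no real place.
\end{enumerate}
For (R5), suppose first that $k$ has no real place. The group is then divisible by (R1) and (R2). Adams operations map it to $K_{2b-a}(k)$ with kernel of finite exponent, and $K_{2b-a}(k)$ has no non-zero divisible subgroup, by localization and Quillen's finite generation theorem. The general case follows by transfer from $k(\sqrt{-1})$.

\subsection{Two towers}
Let $\tHZ$ be the zeroth truncation of $\Sph$ in the effective homotopy $t$-structure, and let $\tilde f_q$ denote very effective covers.

\begin{thm}[{Bachmann \cite[Theorems 16 and 17]{Bachmann}}]\label{thm:bachmann}
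Suppose $\operatorname{char}k\neq 2$. The tower $E_{2q}:=\tilde f_q\KO$ refines to a tower $(E_s)_{s\in\Z}$ with layers
\[
L_s:=E_s/E_{s+1}\simeq\Sigma^{s,\lfloor s/2\rfloor}\begin{cases}\tHZ & s\equiv 0\bmod 8,\\ \HZ/2 & s\equiv1,2\bmod 8,\\ \HZ & s\equiv 4\bmod 8,\\ 0&\text{otherwise.}\end{cases}
\]
The map $\tHZ\to\HZ$ induces $K^{MW}_*\to K^M_*$ on $\pi_0$, and isomorphisms on $\pi_i$ for $i\neq0$.
\end{thm}

We call this the \emph{Hermitian tower}. The \emph{linear tower} is the slice tower $E_s:=f_s\KGL$, with layers $L_s=\Sigma^{2s,s}\HZ$ \cite{Levine}. In both cases $E_1$ is $1$-connective. For $s\ll0$ the map $\pi_0(E_0)_n\to\pi_0(E_s)_n$ is $\mu_n$ in the Hermitian case and $K^M_n\to K_n$ in the linear case. The \emph{leading term} of a map to $E_s$ is its composite with $E_s\to L_s$.

Let $\bar L_s$ be obtained from $L_s$ by replacing $\tHZ$ with $\HZ$. If $s<0$, the fiber of $L_s\to \bar L_s$ lies in homotopy degrees $\leq -4$. Thus $[Y,\Sigma^iL_s]=[Y,\Sigma^i\bar L_s]$ for $Y$ connective and $i\leq1$, and likewise modulo $N$. We use this without comment.

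Let $J$ be the fiber of $E_0\to\bar L_0=\HZ$, and set $\bar E_s:=E_s/J$ for $s\leq0$. The layers of $\bar E_s$ are $L_s,\dots,L_{-1},\HZ$. Finally, the fiber of $\Sph\to\tHZ$ is $1$-connective, so in characteristic unequal to $2$
\begin{equation}\label{eq:pi1}
\pi_1(\Sph)_n(F)\longrightarrow\pi_1(\HZ)_n(F)\quad\text{is surjective.}
\end{equation}

\begin{lem}\label{lem:torsion}
Fix $\ell$. In either tower, the connecting map $\delta:E_s/E_t\to\Sigma\bar L_t$ has finite order for all $s<t$.
\end{lem}

\begin{proof}
We must extend a non-zero multiple of $E_t\to\bar L_t$ over $E_s$. Consider the linear tower. Choose $a>1$ prime to $\ell$. The stable Adams operation $\psi^a$ on $\KGL_{(\ell)}$ \cite{Riou} preserves the tower, and it acts on $L_j$ by $a^j$ because $[\HZ,\HZ]=\Z$. Hence $\prod_{j=s}^{t-1}(\psi^a-a^j)$ lifts to a map $E_s\to E_t$. On $E_t$, the leading term of this lift is $\prod_j(a^t-a^j)$ times the projection.

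In the Hermitian tower only the case $t=2q$ with $q$ even needs proof. The forgetful map sends $E_s$ to $f_{\lfloor s/2\rfloor}\KGL$ and $E_t$ to $f_q\KGL$. By the linear case, a non-zero multiple of the composite $E_t\to f_q\KGL\to\Sigma^{2q,q}\HZ$ extends over $E_s$. Now $\HZ$ lies in the heart of the effective $t$-structure, so $[E_t,\bar L_t]=[L_t,\bar L_t]$ is generated by the projection. The composite above is a non-zero multiple of this generator, since it records the rank of a symmetric or symplectic form.
\end{proof}

\subsection{Test maps}
Fix one of the two towers, a prime $\ell$, and $\eps\in\{0,1\}$.

\begin{defn}
Let $s<0$. A \emph{test map} for $(s,N)$ is a map $y:Y\to\bar E_s/N$ over $k$ such that:
\begin{enumerate}[label=(T\arabic*),noitemsep,topsep=1pt]
\item the group $[Y,\Sigma\bar L_t]$ is killed by $4$ for $s<t\leq0$;
\item for some multiple $M$ of $N$ and all $F$ and $n$, the image of $\pi_\eps(Y)_n(F)$ in $\pi_\eps(L_s/N)_n(F)$ contains the image of $\pi_\eps(L_s/M)_n(F)$.
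\end{enumerate}
\end{defn}

If $\ell=\operatorname{char}k$, then $Y=0$ gives test maps by (R2).

\begin{prop}\label{prop:criterion}
If test maps exist for all $s<0$ and all $N$, then $\pi_\eps(\bar E_s)_n(F)\to\pi_\eps(E_s/E_t)_n(F)$ is surjective for all $s<t\leq0$, all $n$ and all $F$.
\end{prop}

\begin{proof}
We omit $n$ and $F$ from the notation. Lifting one layer at a time, it suffices to show that each map $\delta:C:=E_{s_0}/E_t\to\Sigma\bar L_t$ with $s_0<t\leq 0$ vanishes on $\pi_\eps$. By Lemma \ref{lem:torsion}, choose $N_0$ divisible by $\ell^2$ with $N_0\delta=0$, and an extension $\delta_0:C/N_0\to\Sigma\bar L_t$. For $s_0\leq s\leq t$ and $N_0\mid N$, put $C_s=E_s/E_t$ and let $\delta_N$ be the composite of $C_s/N\to C/N_0$ with $\delta_0$.

We claim that $\delta_Ny=0$ if $y$ is a test map for $(s,N)$, with $s<t$ and $N_0^3\mid N$. The reduction of $\delta_0$ and the map $\delta/N_0$ are two maps $C/N_0\to\Sigma\bar L_t/N_0$ that agree on $C$. Their difference therefore factors through a map $\Sigma C\to\Sigma\bar L_t/N_0$. Any such map is killed by $N_0^2$, so the two maps agree on $C/N$. But $\delta/N_0$ vanishes on $\bar E_{s_0}/N_0$. Hence $\delta_Ny$ is divisible by $N_0$ in $[Y,\Sigma\bar L_t]$, and it is zero by (T1).

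We now show, by descending induction on $s$, that $\delta_N$ kills $\pi_\eps(C_s/N)$ for all large $N$. This is clear for $s=t$. Suppose it holds for $s+1$ and some $N$ divisible by $N_0^3$. Take a test map $y$ for $(s,N)$, and $M$ as in (T2). The reduction modulo $N$ of any $x\in\pi_\eps(C_s/M)$ is the sum of a class coming from $\pi_\eps(Y)$ and a class coming from $\pi_\eps(C_{s+1}/N)$. Both are killed by $\delta_N$, so $\delta_M(x)=0$. The case $s=s_0$ gives the result.
\end{proof}

\section{Cyclotomic Moore spectra and the degree map}
The goal of this section is to prove Theorem \ref{thmintro:main} in characteristic unequal to $2$. Subsection \ref{ss:moore} constructs the sources of our test maps. Subsection \ref{ss:reduction} reduces the theorem to a lifting problem over the prime field, and Subsection \ref{ss:lift} solves that problem.

\subsection{Cyclotomic Moore spectra}\label{ss:moore}
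Let $\ell$ be invertible in $k$, and let $\kappa$ be the $\ell$-adic cyclotomic character of $k$. Fix $w\geq1$ such that the image $\Gamma$ of $\kappa^w$, an open subgroup of $\Z_\ell^\times$, is procyclic. This is automatic if $w$ is even.

Let $k_N$ be the splitting field of $\mu_N^{\otimes w}$, and put $k_\infty=\bigcup_N k_N$ and $F_N=F\otimes_kk_N$. Choose a topological generator $\gamma$ of $\mathrm{Gal}(k_\infty/k)=\Gamma$ such that $e:=\kappa^w(\gamma)$ is an integer, and choose a generator $\zeta$ of $\Z_\ell(w)$. Define
\[
X_N:=\operatorname{cone}\bigl(\gamma-e:\Sigma^\infty(\Spec k_N)_+\longrightarrow\Sigma^\infty(\Spec k_N)_+\bigr).
\]
These spectra form an inverse system. The class $\zeta\in H^0(k_N,\Z/N(w))$ is killed by $\gamma-e$, and $H^{-1}(k_N,\Z/N(w))=0$. So $\zeta$ extends uniquely to a map $\xi:X_N\to\Sigma^{0,w}\HZ/N$, compatibly as $N$ varies.

\begin{prop}\label{prop:generation}
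Suppose $\ell^2\mid N$ and $1+N\Z_\ell\subset\Gamma$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The map $\xi_*:\pi_0(X_N)_m(F)\to H^m(F,\mu_N^{\otimes(m+w)})$ is surjective. Equivalently, every class in the target has the form $\Tr_{F_N/F}(y\zeta)$ with $y\in K^M_m(F_N)$.
\item Suppose $k$ is a prime field of characteristic unequal to $2$ and $w$ is even. Then the image of $\xi_*:\pi_1(X_N)_m(F)\to H^{m-1}(F,\mu_N^{\otimes(m+w)})$ contains every class that lifts to $H^{m-1}(F,\mu_{\ell N}^{\otimes(m+w)})$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $m\geq0$. Let $P$ be the \'etale sheaf $\Z_{(\ell)}[\Spec k_N]$. The cokernel of $\gamma-e$ on $P$ has stalk $\Z_{(\ell)}/(e^{[k_N:k]}-1)$. This has order $N$, because $e^{[k_N:k]}$ topologically generates $1+N\Z_\ell$. Hence
\begin{equation}\label{eq:resolution}
0\longrightarrow P\xrightarrow{\ \gamma-e\ }P\xrightarrow{\ \zeta\ }\mu_N^{\otimes w}\longrightarrow0
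\end{equation}
is exact. Tensor this sequence with $\Z(m)$. By (R1) and the five lemma, $\xi$ induces isomorphisms
\[
\pi_i(X_N\wedge\HZ)_m(F)\cong H^{m-i}(F,\mu_N^{\otimes(m+w)})\qquad(i\geq0).
\]
For $i=0$ the left side is a quotient of $K^M_m(F_N)$, and therefore of $K^{MW}_m(F_N)$. This proves (1).

For (2), the unit $\Sph\to\HZ$ gives a map from the first of the following exact sequences to the second:
\[
\begin{array}{ccccccc}
\pi_1(\Sph)_m(F_N)&\to&\pi_1(X_N)_m(F)&\to&K^{MW}_m(F_N)&\xrightarrow{\gamma_*-e}&K^{MW}_m(F_N),\\[3pt]
\pi_1(\HZ)_m(F_N)&\to&\pi_1(X_N\wedge\HZ)_m(F)&\xrightarrow{\partial}&K^M_m(F_N)&\xrightarrow{\gamma_*-e}&K^M_m(F_N).
\end{array}
\]
Let $x$ be a class that lifts as in (2). By \eqref{eq:pi1}, it suffices to lift $\partial x$ to an element of $K^{MW}_m(F_N)$ killed by $\gamma_*-e$. If $\ell$ is odd, $K^M_m$ is a natural direct summand of $K^{MW}_m$ by (R3), and we are done.

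Let $\ell=2$. Write $k_{2N}=k_N(\sqrt u)$, and let $\bar x\in K^M_{m-1}(F)/2$ be the reduction of $x$. We claim that $\partial x$ is congruent modulo $2$ to either $0$ or $\{u\}\bar x$. By Shapiro's lemma, $\partial x\bmod 2$ is computed by restricting $x$ to $F_N$ and applying the connecting map of a pushout of \eqref{eq:resolution} along a map $P\to\Z/2$. Over $k_N$ this pushout is an extension of $\Z/N$ by $\Z/2$ with trivial Galois action. It is therefore split or equal to the constant extension $\Z/2N$.

The Galois group of $k_N$ acts on the extension $\mu_{2N}^{\otimes w}$ through $1+N\chi_u$, where $\chi_u$ is the quadratic character of $u$. Thus the connecting maps of $\Z/2N$ and $\mu_{2N}^{\otimes w}$ differ by $x\mapsto\{u\}\bar x$. The second one kills $x$ by hypothesis, and the claim follows.

Choose $q_0\in I^{m-1}(F)$ lifting $\bar x$. Put $q=0$ or $q=\langle1,-u\rangle q_0\in I^m(F_N)$, according to the two cases. By (R3), the pair $(\partial x,q)$ is an element of $K^{MW}_m(F_N)$. Since $k_{2N}/k$ is Galois, $\gamma(u)/u$ is a square, so $\gamma$ fixes $q$. Since $w$ is even, $k_{2N}$ is finite or totally real. Hence $u$ is a sum of four squares in $k_N$, and $4q=0$. Finally $e$ is a square in $\Z_2^\times$, so $e\equiv1\bmod8$. Thus $(\gamma_*-e)q=0$, as required.
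\end{proof}

\subsection{The degree map and the first reduction}\label{ss:reduction}
For the rest of this section, $k$ is a prime field of characteristic unequal to $2$, and we use the Hermitian tower.

\begin{thm}\label{thm:main}
For all $s<0$, all $n$ and all $F$, the sequence
\[
0\longrightarrow\pi_0(E_{s+1})_n(F)\longrightarrow\pi_0(E_s)_n(F)\longrightarrow\pi_0(L_s)_n(F)\longrightarrow0
\]
is exact. In particular, $\mu_n$ is injective.
\end{thm}

By (R1), the groups $\pi_0(L_s)_n(F)$ for $s=-4j$, $2-8j$ and $1-8j$ are those listed in Theorem \ref{thmintro:main}(2).

Fix $\ell\neq\operatorname{char}k$, $\eps\in\{0,1\}$, and $s<0$ with $L_s\neq0$. We define a sphere $B$, spectra $Y_M$, and maps $\xi:Y_M\to L_s/N$ for $N\mid M$, as follows.
\begin{enumerate}[label=(\Roman*),noitemsep,topsep=1pt]
\item If $4\mid s$, take $w=-s/2$, $B=S^{s,s}$ and $Y_M=X_M\wedge B$. Since $\bar L_s=B\wedge\Sigma^{0,w}\HZ$, Subsection \ref{ss:moore} provides $\xi$.
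\item If $s\equiv1,2\bmod8$, so that $\ell=2$, take $Y_M=B=S^{s,s-\eps}$. The group $[B,L_s]$ is $H^0(k,\Z/2)$, and $\xi$ is the reduction of its generator.
\end{enumerate}

\begin{prop}\label{prop:lift}
For every $N$, the map $\xi:Y_M\to L_s/N$ lifts to $\bar E_s/N$ if $M$ is large enough.
\end{prop}

We prove this in the next subsection.

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:lift}]
We check that the lifts are test maps. Condition (T1) is clear when $\bar L_t$ is a suspension of $\HZ/2$, so suppose $4\mid t$. In case (I), $[Y_M,\Sigma\bar L_t]$ is an extension of two subquotients of the motivic cohomology of $k_M$, in degrees $t-s\geq4$ and $t-s+1$. In case (II) it is a motivic cohomology group of $k$ in degree $t-s+1\geq3$. So (T1) follows from (R5).

In case (I), condition (T2) is Proposition \ref{prop:generation}. In case (II), $L_s$ is killed by $2$, so $\pi_\eps(L_s/2N)$ and $\pi_\eps(L_s)$ have the same image in $\pi_\eps(L_s/N)$. By (R1), $\pi_\eps(B)_n(F)=K^{MW}_{n+s-\eps}(F)$ surjects onto $\pi_\eps(L_s)_n(F)$, which gives (T2).

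Proposition \ref{prop:criterion} now applies at every prime, so its conclusion holds integrally for $\eps=0,1$. Taking $\eps=1$ and $t=0$, we find that $K^M_n(F)=\pi_0(\bar E_0)_n(F)$ injects into $\pi_0(\bar E_s)_n(F)$. An element of $\ker\mu_n$ therefore vanishes in $K^M_n(F)$. It also vanishes in $W(F)$, because $\mu_*$ commutes with $\eta$ and is bijective in negative degrees. By (R3), $\mu_n$ is injective.

By \eqref{eq:pi1}, $\pi_0(J)$ injects into $\pi_0(E_0)$, and hence into $\pi_0(E_s)$. Moreover $\pi_{-1}(J)=0$. Thus $\pi_\eps(E_s)\to\pi_\eps(\bar E_s)$ is surjective for $\eps=0,1$. Taking $t=s+1$, we conclude that $\pi_\eps(E_s)\to\pi_\eps(L_s)$ is surjective for $\eps=0,1$, which is the assertion.
\end{proof}

\subsection{Lifting over the prime field: proof of Proposition \ref{prop:lift}}\label{ss:lift}
The main case is $k=\Q$ and $\ell=2$. We first treat the sphere $B$. For a real field $K$, call an element of $[B,L_s/N]_K$ \emph{basic} if it generates $H^0(K,\mu_N^{\otimes w})\cong\Z/N$ in case (I), or if it equals $\xi$ in case (II).

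\begin{lem}\label{lem:real}
Let $k=\Q$ and $\ell=2$. Basic elements lift to $[B,E_s/N]_K$ in the following situations:
\begin{enumerate}[noitemsep,topsep=1pt]
\item $K=\R$, with $s$ and $N$ arbitrary;
\item $K=\Q$, $N=2$ and $s\equiv0,1\bmod8$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t<s$ and $i\leq0$, the group $[B,\Sigma^iL_t/N]_K$ vanishes for degree reasons, except when $s\equiv2\bmod 8$, $t=s-1$ and $i=0$. In that case reduction from $2N$ to $N$ is zero on it. Hence $[B,E_s/N]_K\to[B,\KO/N]_K$ is injective, and its image contains all reductions of classes modulo $2N$.

Over $\cplx$, cohomology with finite coefficients is concentrated in degree $0$, so $[B,E_s/N]_\cplx\cong[B,L_s/N]_\cplx$. It follows that $[B,\KO^\wedge_2]_\cplx$ is $\Z_2$ in case (I) and $\Z/2$ in case (II). Let $g$ be a generator.

It suffices to show that $g\bmod 4N$ comes from a class over $K$. Indeed, the reduction of that class modulo $2N$ lifts to $E_s/2N$. After one more reduction, its leading term lies in the cyclic group generated by a basic element. It generates this group, since it does so over $\cplx$.

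Suppose that $4\mid s$, or that $s\equiv1\bmod 8$ and $\eps=1$. Then $[B,\KO/N]_K=GW^0_i(K;\Z/N)$, with $i=-s$ or $i=2-s$ respectively. By Karoubi's comparison theorem \cite{Karoubi}, the map $GW^0_i(\R;\Z/N)\to GW^0_i(\cplx;\Z/N)$ is the one induced by the sum map $BO\times BO\to BO$. It is therefore surjective. Moreover, the unit map $\pi^s_{8j}(S^0;\Z/8)\to\pi_{8j}(BO;\Z/8)$ is surjective, since $\pi^s_{8j-1}$ contains an element of order $8$ with $e$-invariant $1/8$ \cite{Adams}. So $g\bmod8$ is defined over $\Q$ when $i=8j$. Multiplying by the topological Hopf map gives the same for $i=8j+1$.

In the remaining cases $g$ has order $2$. By the Karoubi periodicity sequence, the cokernel of $\eta$ on the homotopy of $\KO^\wedge_2$ over $\cplx$ embeds in the torsion-free group $K_*(\cplx;\Z_2)$. Hence $g$ is $\eta$ or $\eta^2$ times one of the generators just treated, with $i\equiv0,1\bmod 8$.
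\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lift}]
For an extension $K$ of $k$, put $h^i_K(Z)=\colim_M[Y_M,\Sigma^iZ]_K$, and write $h^i=h^i_k$. We must show that the boundary $o\in h^1(\bar E_{s+1}/N)$ of $\xi\in h^0(L_s/N)$ vanishes. In case (I) there is a long exact sequence
\begin{equation}\label{eq:descent}
\cdots\to h^i_K(Z)\to[B,\Sigma^iZ]_{K\otimes k_\infty}\xrightarrow{\gamma-e}[B,\Sigma^iZ]_{K\otimes k_\infty}\to h^{i+1}_K(Z)\to\cdots.
\end{equation}

If $k$ is finite or $\ell$ is odd, then $h^1(\bar L_t/N)=0$ for $s<t\leq 0$. Indeed, for finite $k$ only the cohomology of $k_\infty$ in degrees $\geq1$, or of $k$ in degrees $\geq2$, is involved. For odd $\ell$ only degrees $\geq4$ are involved. So assume that $k=\Q$ and $\ell=2$.

\emph{Step 1: $o$ vanishes over $\R$.} In case (II) this is Lemma \ref{lem:real}(1). In case (I) the field $k_\infty$ is totally real. So for $K=\R$, the middle terms of \eqref{eq:descent} are the groups of locally constant functions $\Gamma\to[B,\Sigma^iZ]_\R$. If $Z$ is killed by a power of $2$, then $\gamma-e$ is surjective on these groups, and evaluation at $1\in\Gamma$ identifies its kernel with $[B,\Sigma^iZ]_\R$. Thus $h^i_\R(Z)=[B,\Sigma^iZ]_\R$, and Lemma \ref{lem:real}(1) applies again.

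\emph{Step 2: the image $\omega_N$ of $o$ in $h^1(L_{s+1}/N)$ vanishes.} We may assume $s\equiv0,1\bmod8$, since otherwise $L_{s+1}=0$. Then $L_{s+1}$ is killed by $2$. As $\omega_N$ is the reduction of $\omega_{2N}$, it comes from $h^1(L_{s+1})$, which injects into $h^1(L_{s+1}/2)$. So it suffices to show that $\omega_2=0$. In case (II) this is Lemma \ref{lem:real}(2). In case (I), restrict the lift given by that lemma to $k_M$. It is fixed by $\gamma$ and killed by $4$, hence killed by $\gamma-e$. It therefore extends to $Y_M$, with leading term $\xi$, and $\omega_2=0$.

\emph{Step 3: comparison of layers.} Let $s<t\leq0$. We claim that $h^0(\bar L_t/N)\to h^0_\R(\bar L_t/N)$ is surjective, and that $h^1(\bar L_t/N)\to h^1_\R(\bar L_t/N)$ is injective if $t\geq s+2$. For $i=0,1$, the spectrum $\Sigma^i\bar L_t/N$ is a sum of spectra $B\wedge\Sigma^{a,b}\HZ/N'$, with $a\geq t-s+i$ and $N'\in\{2,N\}$. If $a=1$, then $N'=2$.

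Suppose $a\leq b$. In case (II), $h^0_K$ of such a summand is $H^a(K,\mu_{N'}^{\otimes b})$. In case (I), (R1) and \eqref{eq:resolution} identify it with
\[
\colim_M\operatorname{Ext}^a_{K_{\text{\'et}}}(\mu_M^{\otimes w},\mu_{N'}^{\otimes b})=H^a(K,\mu_{N'}^{\otimes(b-w)}).
\]
In both cases (R4) applies. If $a>b$, the summand contributes nothing over $\Q$ or $\R$. This is clear in case (II). In case (I) it occurs only for $t=0$ and $i=1$, where $a=b+1$ and $b=-s\geq4$. The group in question is then the cokernel of $\gamma-e$ on $K^M_b(K\otimes k_\infty)/N$. By (R4), the latter is the group of locally constant functions $\Gamma\to\Z/2$, so the cokernel is zero.

\emph{Step 4: conclusion.} Suppose that $o$ comes from a class $o_t\in h^1(\bar E_t/N)$ that vanishes over $\R$. This holds for $t=s+1$ by Step 1. The image of $o_t$ in $h^1(\bar L_t/N)$ is zero, by Step 2 if $t=s+1$ and by Step 3 otherwise. If $t=0$, we are done. If not, lift $o_t$ to $o_{t+1}\in h^1(\bar E_{t+1}/N)$. Over $\R$ this lift is the boundary of a class in $h^0_\R(L_t/N)$, which comes from $\Q$ by Step 3. Subtracting its boundary, we may assume that $o_{t+1}$ vanishes over $\R$. By induction, $o=0$.
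\end{proof}

\section{Applications}
In this section we use the linear tower. Subsection \ref{ss:milnor} compares Milnor and Quillen K-theory and completes the proof of Theorem \ref{thmintro:main}. Subsections \ref{ss:suslin} and \ref{ss:exceptional} prove Suslin's conjecture.

\subsection{Milnor K-theory and Quillen K-theory}\label{ss:milnor}
Call the pair $(k,\ell)$ \emph{good} if $\ell$ is invertible in $k$ and $\kappa$ has procyclic image. Then Subsection \ref{ss:moore} applies for every $w$. Also $k$ has no real place if $\ell=2$, so $\operatorname{cd}_\ell k\leq2$. If $\ell\neq\operatorname{char}F$, then $F$ contains a field $k$ with $(k,\ell)$ good, unless $\ell=2$ and $F$ is exceptional.

\begin{thm}\label{thm:milnor}
The kernel of $K^M_n(F)\to K_n(F)$ is killed by $2$, and it is zero if $F$ is non-exceptional.
\end{thm}

\begin{proof}
The first assertion follows from the second by transfer from $F(\sqrt{-1})$. By Proposition \ref{prop:criterion}, it suffices to construct test maps for $\eps=1$ when $(k,\ell)$ is good. We may take $N$ large, since reductions of test maps are test maps. Given $s<0$, take $w=1-s$ and $Y=S^{2s,2s-1}\wedge(\Spec k_N)_+$. Then $\zeta$ is a map $Y\to L_s/N$. For $t>s$, the groups $[Y,\Sigma L_t]$ and $[Y,\Sigma L_t/N]$ are cohomology groups of $k_N$ in degree $2(t-s)+1\geq3$, so they vanish. Thus $\zeta$ lifts to $\bar E_s/N$, and (T1) holds. Condition (T2) is Proposition \ref{prop:generation}(1).
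\end{proof}

\begin{cor}\label{cor:char2}
If $F$ has characteristic $2$, then $\mu_n$ is injective for all $n$.
\end{cor}

\begin{proof}
The forgetful map $\KO\to\KGL$ is unital, so an element of $\ker\mu_n$ vanishes in $K^M_n(F)$ by Theorem \ref{thm:milnor}. It vanishes in $W(F)$ because $\mu_*$ is bijective in negative degrees \cite[\S 9]{KRO}. Now apply (R3).
\end{proof}

\subsection{The Suslin--Hurewicz map}\label{ss:suslin}
Put $d=(n-1)!$. Let $c:K_n(F)\to K^M_n(F)$ be induced by the motivic Chern class $c_n:\Z\times BGL\to K(\Z(n),2n)$. The product formula gives
\begin{equation}\label{eq:product}
c_n(\{a\}x)=\pm(n-1)\{a\}c_{n-1}(x),
\end{equation}
so $c$ is $\pm d$ on symbols. The formula also holds with finite coefficients for $n\geq 4$; see \cite[V \S 11]{KBook}.

For infinite $F$, the Suslin--Hurewicz map is the Hurewicz map to $H_n(GL(F))$, followed by Suslin's isomorphism $H_n(GL(F))/H_n(GL_{n-1}(F))\cong K^M_n(F)$. That isomorphism takes the product of $n$ classes $a_i\in H_1(GL_1(F))$ to $\{a_1,\dots,a_n\}$ \cite[Theorem 3.4]{Suslin}. The map $c$ also factors through $H_n(GL(F))$. It kills $H_n(GL_{n-1}(F))$, and by the Whitney formula it has the same values on these products, up to a universal sign. So the two maps agree up to sign.

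\begin{thm}\label{thm:suslin}
For every field $F$ and every $n\geq1$, we have $c(K_n(F))=dK^M_n(F)$.
\end{thm}

We may assume $n\geq3$. Fix $\ell$, and fix $N$ divisible by $\ell^2$ and by the $\ell$-part of $d$. It suffices to show that $c(x)\in dK^M_n(F)$ modulo $N$ for all $x$. If $\ell=\operatorname{char}F$, this is clear, since $K_n(F)/N=K^M_n(F)/N$ by \cite{GL}.

The homotopy sheaves of $\KGL/N$ and $E_s/N$ are cycle modules in the sense of \cite{Rost}, but $c$ is only a morphism of sheaves. The next lemma supplies the compatibility with transfers that we need.

\begin{lem}\label{lem:transfer}
Let $A_*$ and $A'_*$ be cycle modules, and let $f:A_n\to A'_n$ be a morphism of the associated unramified sheaves, with contraction $f_{-1}$. If $F'/F$ is finite separable, $a\in F'^\times$ and $x\in A_{n-1}(F')$, then
\[
f(\Tr_{F'/F}(\{a\}x))=\Tr_{F'/F}(\{a\}f_{-1}(x)).
\]
\end{lem}

\begin{proof}
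Contraction and purity are natural in the sheaf, so $f(\{a\}x)=\{a\}f_{-1}(x)$ and $\partial_vf=f_{-1}\partial_v$ for residue maps. Transfers on $A_{n-1}$ along simple extensions are determined by residues on $A_n$, through the Milnor exact sequence and reciprocity on $\pone$. Hence $f_{-1}$ commutes with them.

Put $\alpha=\{1+t(a-1)\}x\in A_n(F'(t))$ and $\Delta=f(\Tr\alpha)-\Tr f(\alpha)\in A'_n(F(t))$. By the above, all residues of $\Delta$ on $\A^1_F$ vanish, so $\Delta$ is constant. Its value at $t=0$ is zero, and its value at $t=1$ is the difference of the two sides.
\end{proof}

Suppose $(k,\ell)$ is good. For $j\geq1$, write $k^{(j)}_\infty$ for the field $k_\infty$ attached to $w=j$. It has $\ell$-cohomological dimension at most $1$. Hence $K^M_{2j}(k^{(j)}_\infty)/N=0$, and the leading term gives an isomorphism
\[
K_{2j}(k^{(j)}_\infty;\Z/N)=\pi_0(E_{-j}/N)_{2j}(k^{(j)}_\infty)\cong\mu_N^{\otimes j}.
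\]
Choose a generator $b_j$, defined over a finite subextension $k^{(j)}$. We are free to enlarge $k^{(j)}$.

\begin{lem}[{cf.\ \cite{KahnSemi}}]\label{lem:decomposition}
Let $(k,\ell)$ be good and $r\geq0$. For $M$ large, every class in the image of $\pi_0(E_{-r}/M)_n(F)\to\pi_0(E_{-r}/N)_n(F)$ has the form
\begin{equation}\label{eq:decomposition}
z+\sum_{j=1}^r\Tr_{F\otimes k^{(j)}/F}(y_jb_j),\qquad z\in K^M_n(F),\quad y_j\in K^M_{n-2j}(F\otimes k^{(j)}).
\end{equation}
\end{lem}

\begin{proof}
This is clear for $r=0$. Suppose $M_1$ works for $r-1$, and take $w=r$. For $M$ large, $k_M$ contains $k^{(r)}$, and over $k_M$ the class $b_r$ is the reduction of a class $b'$ modulo $M_1$. The leading term of $b'$ is again a generator. Let $x$ be a class modulo $M$. By Proposition \ref{prop:generation}(1), there is a $y$ such that $x-\Tr_{F_M/F}(yb')$ has zero leading term modulo $M_1$. This difference comes from $E_{1-r}/M_1$. We conclude by induction and the projection formula.
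\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:suslin} when $(k,\ell)$ is good]
Regard $c$ as a morphism of sheaves $K_n(-;\Z/N)\to K^M_n/N$. For $2j<n$, enlarge $k^{(j)}$ so that the $(n-2j)$-fold contraction of $c$ sends $b_j$ to zero in $K^M_{2j}(k^{(j)})/N$. Write $x\in K_n(F)$ modulo $N$ in the form \eqref{eq:decomposition}, with $r=n$. By Lemma \ref{lem:transfer}, $c$ kills the terms with $2j<n$. The terms with $2j>n$ are zero. A term with $2j=n$ is defined over a finite extension $k'$ of $k$ inside $F$, and $K^M_n(k')/N=0$ because $n\geq3$. Hence $c(x)=\pm dz$ modulo $N$.
\end{proof}

\subsection{Exceptional fields}\label{ss:exceptional}
It remains to treat the case $\ell=2$, $k=\Q$ and $\sqrt{-1}\notin F$. In characteristic $0$ the cases $n=3,4$ are known (\cite[\S1]{AFW}, \cite{Roendigs}), so assume $n\geq5$. Put $r=\lfloor(n-1)/2\rfloor$. Then $r\geq2$ and $2^{r+1}\mid d$. We first show that $c$ is induced by a stable operation on $E_{-r}$, and then that this operation is nearly divisible by $2$.

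\begin{lem}\label{lem:stable}
There is a map $\phi:E_{-r}\to\HZ$ that induces $c$ on $\pi_0(E_{-r})_n$, with integral and with finite coefficients.
\end{lem}

\begin{proof}
Put $q=n-r$, so that $2q>n$. Set $E=f_q\KGL=\Sigma^{2n,n}E_{-r}$, $\mathcal X=\Omega^\infty E$ and $\mathrm Q=\Omega^\infty\Sigma^\infty$. We use the $\pone$-Freudenthal theorem \cite[Theorem 1]{ABH}: in characteristic $0$, if $\mathcal Y$ is weakly $S^{2q,q}$-cellular with $q\geq2$, then the fiber of $\mathcal Y\to\Omega^{2,1}\Sigma^{2,1}\mathcal Y$ is weakly $S^{4q-1,2q}$-cellular. Iterating with \cite[Proposition 4.2.1]{ABH}, the map $\mathcal Y\to\mathrm Q\mathcal Y$ is an $S^{4q-1,2q}$-equivalence. Since $n<2q$, it induces an isomorphism on $H^*(-,\Z(n))$. This applies to each $\mathcal Y=\mathrm Q^i\mathcal X$, because $\Sigma^\infty$ and $\Omega^\infty$ preserve weak $S^{2q,q}$-cellularity \cite[\S 3]{ABH}.

On very effective spectra, $\Omega^\infty$ is conservative and preserves sifted colimits \cite[\S 3.5]{EHKSY}. So $E$ is the realization of its bar resolution $\Sigma^\infty\mathrm Q^\bullet\mathcal X$. We have just seen that this simplicial object has constant cohomology in weight $n$. Hence $[E,\Sigma^{2n,n}\HZ]\cong\widetilde H^{2n}(\mathcal X,\Z(n))$. Let $\phi$ be the desuspension of the map corresponding to $c_n$.
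\end{proof}

The \emph{degree} of a map $E_{-r}\to\HZ$ is its composite with the unit $\Sph\to E_{-r}$. Evaluating on symbols shows that $\phi$ has degree $\pm d$.

\begin{lem}\label{lem:half}
We have $\phi=2\phi'+\theta$, where $\phi'$ has degree $\pm d/2$ and $\theta$ factors through $E_{-r}\to L_{-r}/2$.
\end{lem}

\begin{proof}
By \cite{Spitzweck,Hoyois}, $E_0\simeq\mathbf{MGL}/(x_2,x_3,\dots)$. Here the $x_i$ are polynomial generators of the Lazard ring, $x_1$ maps to the Bott element of $\KGL$, and the others map to zero. We may choose them so that the Hurewicz image of $x_i$ is divisible by $2$ when $i+1$ is a power of $2$. Write this image as $2t_i$ in that case, and as $t_i$ otherwise. Then, $2$-locally, $\HZ\wedge\mathbf{MGL}=\HZ[t_1,t_2,\dots]$.

Thus $\HZ\wedge E_0$ is the tensor product over $\HZ$ of $\HZ[t_1]$ and the modules $\HZ[t_i]/2t_i$ for $i=3,7,15,\dots$. It is therefore the sum of $\HZ[t_1]$ and of suspensions of $\HZ/2$. Since $H^{2j}(\Q,\Z(j))=0$ for $j\neq0$, the group $[E_{-r},\HZ]=[E_0,\Sigma^{2r,r}\HZ]$ is the sum of a group killed by $2$ and a copy of $\Z_{(2)}$ generated by the dual of $t_1^r$. This generator has degree $2^r$. Since $2^{r+1}\mid d$, we obtain $\phi=2\phi'+\theta$ with $2\theta=0$.

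Consequently $\theta$ factors through a map $E_{-r}\to\Sigma^{-1}\HZ/2$. Any such map is killed by $2$, and also by $x_1$, whose Hurewicz image is $2t_1$. So it factors through $(E_{-r}/x_1)/2=L_{-r}/2$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:suslin}]
For $s<-r$, the group $\pi_0(L_s)_n(F)$ is a motivic cohomology group of degree $\leq0$, and of positive weight if the degree is $0$. It is $2$-divisible, by (R1) and the vanishing of $H^0(-,\Z_2(b))$ on finitely generated fields for $b>0$. By Lemma \ref{lem:torsion} it supports no differential. So the cokernel of $\pi_0(E_{-r})_n(F)\to K_n(F)$ is $2$-divisible. It therefore suffices to show, for $x\in\pi_0(E_{-r})_n(F)$, that $\theta(x)=0$ and that $2\phi'(x)\in dK^M_n(F)$ modulo $N$.

Write the leading term of $x$ modulo $2$ as $\tau^ry$, with $y\in K^M_{n-2r}(F)$. Then $\theta(x)=\lambda y$, where $\lambda\in K^M_{2r}(\Q)=\{0,\{-1\}^{2r}\}$ is the image of $\tau^r$. We use the standard action of Steenrod squares on powers of $\tau$, and the fact that the first differential of the linear tower reduces to $Sq^3$ \cite{RO}.
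\begin{itemize}[noitemsep,topsep=1pt]
\item If $r$ is odd, then $0=Sq^1(\tau^ry)=\tau^{r-1}\{-1\}y$. So $\{-1\}y$ is divisible by $2$, and $\{-1\}^2y=0$.
\item If $r\equiv2\bmod4$, then $0=Sq^3(\tau^ry)=\tau^{r-2}\{-1\}^3y$. So $\{-1\}^4y=0$.
\item If $4\mid r$, then $K_{2r}(\R;\Z_2)\to K_{2r}(\cplx;\Z_2)$ is surjective \cite[VI \S3]{KBook}. So over $\R$ there is a $2$-adic class $b$ with leading term $\tau^r$ modulo $2$. In $K^M_n(\R)/2$ we have $\{-1\}^{n-2r}\lambda=c(\{-1\}^{n-2r}b)$. By \eqref{eq:product} this is a multiple of $2r$, so $\lambda=0$.
\end{itemize}
In all three cases $\theta(x)=0$.

Let $F'=F(\sqrt{-1})$, with conjugation $\sigma$. The pair $(\Q(\sqrt{-1}),2)$ is good. Let $\beta$ be the Bott element in $K_2(\Z[\sqrt{-1}];\Z/4)\cong\mu_4$, so that $\sigma\beta=-\beta$. Enlarge the fields $k^{(j)}$ so that $\phi'(b_j)=0$, and so that $b_j$ reduces to $\pm\beta^j$ modulo $4$. Write $x_{F'}$ modulo $N$ in the form \eqref{eq:decomposition}, with $z\in K^M_n(F')$. Since $\phi'$ is stable, it commutes with transfers and with multiplication by symbols. Hence
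\[
2\phi'(x)=\Tr_{F'/F}\phi'(x_{F'})\equiv\pm\tfrac d2\Tr_{F'/F}(z)\pmod N.
\]

By (R1), the mod $4$ motivic spectral sequence of $F'$ is generated by the permanent cycles $y\beta^j$, with $y$ a symbol. So $K_n(F';\Z/4)=\bigoplus_j(K^M_{n-2j}(F')/4)\,\beta^j$, and $\sigma$ preserves this decomposition. The component of $x_{F'}$ with $j=0$ is $z$, so $\sigma z\equiv z\bmod4$. Thus the restriction $z+\sigma z$ of $\Tr_{F'/F}(z)$ vanishes in $K^M_n(F')/2$.

The kernel of $K^M_n(F)/2\to K^M_n(F')/2$ consists of the multiples of $\{-1\}$, by (R1) and the cohomology sequence of a quadratic extension. Hence $\Tr_{F'/F}(z)=2z'+\{-1\}z''$ for some $z'$ and $z''$. Since $d/2$ is even, we get $\frac d2\Tr_{F'/F}(z)=dz'$, which completes the proof.
\end{proof}

\end{document}
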